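\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\OPT}{\mathsf{OPT}}

\begin{document}

\title{Welfare Maximization with Unlimited Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a matching market in which each of $n$ bidders privately knows which of $n$ items she wants, and the bidders may use a shared blackboard for as many rounds as they like. An optimal allocation, together with prices that prove it optimal, fits in $O(n\log n)$ bits. Alon, Nisan, Raz and Weinstein (FOCS'15) asked for the communication complexity of finding such an allocation, noting that no $\omega(n\log n)$ lower bound was known.

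We prove such a bound. Every deterministic protocol needs $\Omega(n\log^2 n)$ bits, even to decide whether a perfect matching exists. More generally, for all $1/n\le\eps\le 1/12$, obtaining a $(1-\eps)$ fraction of the optimal welfare requires $\Omega(n\log n\log(1/\eps))$ bits. These bounds hold even if bidders who have nothing to say are not charged, and in that model they are tight up to a constant factor. Discovering an equilibrium deterministically is therefore strictly more expensive than verifying one.

It follows that deterministic algorithms for perfect matching need $\Omega(n\log n)$ demand queries. The previous lower bound was $\Omega(n)$.
\end{abstract}

\section{Introduction}

This paper is about the total amount of communication needed to find an optimal, or nearly optimal, matching in a bipartite graph. There are $n$ bidders and $n$ items, and each bidder knows only the set of items adjacent to her. The bidders take turns writing on a blackboard that all of them can read. Neither the content of the messages nor the number of rounds is restricted.

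Dobzinski, Nisan and Oren \cite{DNO14} proposed this problem as a basic model of how a market gathers dispersed information, and studied the number of rounds it requires. For constant-factor approximation that question is now well understood. With polylogarithmic messages, $O(\log n)$ rounds suffice \cite{DNO14}. Alon, Nisan, Raz and Weinstein \cite{ANRW15} proved that $\Omega(\log\log n)$ rounds are necessary, and Braverman and Oshman \cite{BO17} raised this to $\Omega(\log n/\log\log n)$.

Much less is known about what remains hard when interaction is free. A greedy protocol finds half of the optimum with $O(n\log n)$ bits. The same number of bits suffices to write down an optimal matching and a vertex cover that certifies it. The last open problem of \cite{ANRW15} is the cost of actually \emph{finding} an optimal matching, for which they point out that no $\omega(n\log n)$ lower bound is known. Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai \cite{BBEMN22} later showed that it is enough to announce $O(n\log n)$ adaptively chosen edges, which take up $O(n\log^2 n)$ bits. To our knowledge, the lower bound has stayed at $\Omega(n\log n)$. We show that no deterministic protocol improves on $n\log^2 n$, and we determine the dependence on the accuracy as well.

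\vspace{0.15in}
\noindent
{\bf Theorem:} Every deterministic protocol that decides whether the graph has a perfect matching communicates $\Omega(n\log^2 n)$ bits. For $1/n\le\eps\le1/12$, every deterministic protocol that finds a $(1-\eps)$-approximate matching, or only estimates the optimum to this accuracy, communicates $\Omega(n\log n\log(1/\eps))$ bits. If bidders may volunteer to speak, and only speakers are charged, both bounds are tight.
\vspace{0.15in}

In economic terms, each additional bit of accuracy costs as much as having every bidder name an item. Prices are the canonical certificate of efficiency \cite{NS06}, and the theorem shows that a deterministic market must communicate a factor of $\log n$ more than the length of that certificate.

The scope of the result is as follows. The lower bounds concern deterministic protocols with one party per bidder. They hold in the usual blackboard model, where the board determines the next speaker and asking a bidder anything costs at least one bit. In that model we do not prove a matching upper bound, and the best published bound we know for the exact problem is $\tilde O(n^{3/2})$ \cite{DNO14,Nis21}. The matching upper bound is for the model with volunteers. It is a variant of the protocol of \cite{BBEMN22}, and our contribution is the lower bound.

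\paragraph{Our Techniques.}
Since both answers have certificates of length $O(n\log n)$, no fooling set or bound on the size of monochromatic rectangles can prove the theorem. We use an adversary that follows the protocol and repeatedly makes what has been learned so far irrelevant.

The adversary keeps the market in block triangular form. Bidders and items are divided into an ordered list of blocks, each with as many bidders as items, and no bidder wants an item of a later block. An edge into an earlier block then lies in no perfect matching. Once about $m/10$ edges are known inside a block of size $m$, the adversary splits the block in two, placing the items of these edges in the earlier part and their bidders in the later part. All of these edges become useless, and the protocol has to start again in both parts. This can go on for $\Omega(\log(1/\eps))$ levels, each of which consumes $\Omega(n)$ edges.

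The difficulty is that messages need not name edges. A bidder may announce any property of her set, and a split must remain consistent with everything she has said, although it removes a constant fraction of her block from her reach. We keep the family of her possible inputs \emph{spread}, by fixing any edges about which she has said too much. Each fixed edge is paid for by $\Omega(\log n)$ bits of communication. A spread family survives the removal of a \emph{random} half of the items with essentially no loss of density. However, the split we need is not random, since the protocol dictates the side of a constant fraction of the items. We resolve this by attaching auxiliary tags to the items in a bidder's input. For an item whose side is dictated, the random choice removes half of its tags and keeps the item.

Spread families and the method of fixing coordinates to restore spreadness come from work on query-to-communication lifting \cite{GLMWZ16,GPW17}. Our halving lemma is a relative of the analysis of the index gadget in \cite{GPW17} and of the spread lemma \cite{ALWZ21,LMMPZ22}. Density arguments of this kind have been applied directly to multiparty problems in \cite{YZ23}. The way our adversary weighs subtrees of the protocol follows the asymmetric Prover--Delayer games of \cite{BGL10}.

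\subsection{More context and related models}

In the two-party model, where the edges are divided between Alice and Bob, the deterministic complexity of perfect matching lies between $\Omega(n\log n)$ \cite{HMT88} and $O(n\log^2n)$ \cite{BBEMN22}; see also \cite{CJSY26}. The communication matrix has rank $2^{O(n\log n)}$ \cite{BN21}, so the rank method cannot close this gap. The additional cost of naming an element when there are many parties is familiar from set disjointness \cite{BO15}. Our theorem says that for matching this cost must be paid $\Omega(\log n)$ times per item.

Nisan \cite{Nis21} studied protocols restricted to \emph{demand queries}, in which a bidder is shown an ordering of the items and returns her first neighbor. The bounds recorded in \cite{BBEMN22} for the exact problem are $\Omega(n)$ and roughly $n^{3/2}$ queries. That paper also explains why the existing approaches, through OR queries and quantum queries, cannot close the gap. Corollary \ref{cor_demand} gives a superlinear lower bound. Adversary arguments for demand queries with a \emph{bounded} number of rounds appear in \cite{Nis21} and, with nearly optimal parameters, in \cite{MMS26}.

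The factor $n\log(1/\eps)$ is the same as in the oracle lower bound of Nemirovski and Yudin for convex minimization \cite{NY83}. That bound does not apply here, because it uses general convex functions and allows only local queries to them.

\subsection{Open problems}

Our adversary chooses the blocks after seeing which edges the protocol has examined, so the proof says nothing about randomized protocols. We do not know whether they can find a maximum matching with $o(n\log^2 n)$ bits. The proof also uses the fact that a single party sees few edges, and it leaves the two-party gap open.

When bidders cannot volunteer, the deterministic complexity is now known to lie between $\Omega(n\log^2n)$ and $\tilde O(n^{3/2})$. By our upper bound, any improvement of the lower bound must come from the cost of finding out who should speak next. Finally, this paper does not address the conjecture in \cite{ANRW15} that exact matching requires polynomially many rounds.

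\section{Preliminaries}

Logarithms are to base $2$, except for $\ln$. We write $x\in_R\cX$ for a uniformly random element of a finite set $\cX$, and $x_I$ for the restriction of a tuple $x$ to a set $I$ of positions. For a real random variable $Z$, let $\|Z\|_q:=(\E|Z|^q)^{1/q}$. Throughout, $n$ is larger than a suitable absolute constant.

\subsection{Communication Model}

The input is a bipartite graph $G=(U,V,E)$ with $|U|=|V|=n$. Bidder $u\in U$ holds her set of neighbors in the item set $V$. We write $|\cM(G)|$ for the size of a maximum matching.

A deterministic \emph{protocol} $\pi$ is a finite rooted tree. Each internal node belongs to a bidder, whose input determines the child to which the protocol moves. Each leaf is labeled with an output. The path followed on input $G$ is the \emph{transcript} $\Pi(G)$.

\begin{definition}[Cost]\label{def_cost}
For a node $\nu$ of $\pi$, let $L(\nu)$ be the number of leaves in the subtree of $\nu$. The \emph{cost} of $\pi$ is $\cost(\pi):=\log L(\mathrm{root})$.
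\end{definition}

A blackboard protocol in the usual sense that writes at most $c$ bits is a binary tree of depth at most $c$, so it has cost at most $c$. A simultaneous round can be played one bidder at a time. Hence a lower bound on the cost is a lower bound on the usual communication complexity, for any number of rounds.

The definition also covers protocols \emph{with volunteers}. In a step of such a protocol, each bidder decides from her input and the board whether she wants to speak. The first bidder who does, in a fixed order, writes her name and a message. If nobody does, a one-bit blank is written. All of this is encoded in a prefix-free way, and only the bits on the board are counted. To view it as a tree, ask the bidders in order until one of them speaks, and discard unreachable nodes. Distinct leaves correspond to distinct boards, so the cost is again at most the maximum length of the board.

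\begin{definition}[Approximation]
A protocol \emph{finds a $(1-\eps)$-approximate matching} if on every input $G$ it outputs a matching of $G$ of size at least $(1-\eps)|\cM(G)|$. It \emph{$(1-\eps)$-estimates the optimum} if it always outputs a number between $(1-\eps)|\cM(G)|$ and $|\cM(G)|$.
\end{definition}

A protocol for the first task also solves the second, so we prove the lower bound for estimation.

\subsection{Spread families}

Let $\Sigma$ be a finite alphabet and $P$ a finite set of positions. We allow $P=\emptyset$, in which case $\Sigma^P$ consists of the empty tuple.

\begin{definition}[Spread family]
A nonempty set $\cX\subseteq\Sigma^P$ is \emph{$\rho$-spread} if for all $I\subseteq P$ and $z\in\Sigma^I$,
\[ \Pr_{x\in_R\cX}[x_I=z]\le\rho^{|I|}. \]
\end{definition}

For example, if $\cA\subseteq\Sigma$ and $|\cA|\ge1/\rho$, then $\cA^P$ is $\rho$-spread. The following standard lemma (cf.\ \cite{GLMWZ16,GPW17}) makes any family spread by fixing some positions.

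\begin{lemma}[Restoring spreadness]\label{lem_restore}
For every nonempty $\cX\subseteq\Sigma^P$ and every $\rho>0$, there are $I\subseteq P$ and $z\in\Sigma^I$ such that the family
\[ \cX':=\{x_{P\setminus I}\;:\;x\in\cX,\ x_I=z\} \]
is $\rho$-spread and $|\cX'|\ge\rho^{|I|}|\cX|$.
\end{lemma}

\begin{proof}
Among all pairs $(I,z)$ with $\Pr[x_I=z]\ge\rho^{|I|}$, choose one with $|I|$ as large as possible. Such pairs exist, since $I=\emptyset$ qualifies. If $\cX'$ violated the definition at some $(J,w)$, then $J$ would be nonempty and $\Pr[x_I=z,\ x_J=w]>\rho^{|I|+|J|}$, contradicting the choice of $I$.
\end{proof}

\section{An adversary for unrestricted protocols}\label{sec_adv}

Fix a parameter $\gamma$ with $n^{-1/100}\le\gamma\le1/2$. The adversary will split blocks until their size falls below $\gamma n$. Set
\[ d:=\lceil n^{0.1}\rceil,\qquad h:=\lfloor\log_{3/2}(1/\gamma)\rfloor+1,\qquad \Sigma:=V\times\{\pm1\}^h,\qquad \rho_s:=6^s\,n^{-0.95}. \]
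Since $h\le0.0172\log n+1$, we have
\begin{equation}\label{eq_params}
2^h\le n^{0.02},\qquad |\Sigma|\le n^{1.02},\qquad \rho_s\le n^{-0.9}\quad\text{for all } s\le h.
\end{equation}
We say that the symbol $(v,\tau)\in\Sigma$ \emph{names} the item $v$ and has \emph{tag} $\tau$. The adversary describes the input of a bidder by a \emph{list} in $\Sigma^{[d]}$, and her neighbors are the items named in the list. Tags, order and repetitions do not affect the graph. Every list determines a neighbor set, and hence the bidder's behavior in the protocol.

\paragraph{Notation.}
A \emph{state} of the adversary consists of the following data.
\begin{itemize}
\item A node $\nu$ of the protocol.
\item An ordered sequence of \emph{blocks} $(B_1,T_1),\ldots,(B_k,T_k)$, where the $B_i$ partition $U$, the $T_i$ partition $V$, and $|B_i|=|T_i|$. This common value is the \emph{size} of the block. Each block also has an integer \emph{depth}. We write $T_{\le i}:=T_1\cup\cdots\cup T_i$, and define $T_{<i}$ and $B_{\le i}$ similarly.
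\item For each bidder $u$, a set $P_u\subseteq[d]$ of \emph{free} positions, and a fixed symbol in every other position. The latter are her \emph{exposed entries}.
\item For each bidder $u$, an alphabet $\cA_u\subseteq\Sigma$ and a nonempty family $\cX_u\subseteq\cA_u^{P_u}$.
\end{itemize}
A \emph{completion} of the state is a graph obtained by filling the free positions of every bidder $u$ with some member of $\cX_u$. The \emph{deficiency} of $u$ is
\[ D_u:=\log\frac{|\cA_u|^{|P_u|}}{|\cX_u|}\;\ge\;0. \]
An exposed entry of a bidder in $B_i$ is \emph{live} if it names an item of $T_i$. A block is \emph{open} if its size is at least $\gamma n$.

\begin{definition}[Valid state]\label{def_valid}
A state is \emph{valid} if every completion reaches $\nu$, and the following hold for every block $(B_i,T_i)$, of size $m$ and depth $s$, and every $u\in B_i$.
\begin{enumerate}[(V1)]
\item $3^{-s}n\le m\le(2/3)^sn$ and $m\ge\gamma n/3$.
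\item The items named by symbols of $\cA_u$ are exactly those of $T_{\le i}$. Whether $(v,\tau)\in\cA_u$ depends only on $v$ and $\tau_1,\ldots,\tau_s$.
\item Every exposed entry of $u$ names an item of $T_{\le i}$.
\item $\cX_u$ is $\rho_s$-spread.
\end{enumerate}
\end{definition}

The next definition describes what is needed to split a block.

\begin{definition}[Cut]\label{def_cut}
A \emph{cut} of a block $(B_i,T_i)$ of size $m$ and depth $s$ consists of a set $T''\subseteq T_i$ and, for every $u\in B_i$, sets $\cA'_u\subseteq\cA_u$ and $\cX'_u\subseteq\cX_u\cap(\cA'_u)^{P_u}$, such that:
\begin{enumerate}[(C1)]
\item $m/3\le|T''|\le2m/3$, and no live entry of the block names an item of $T''$.
\item The items named by symbols of $\cA'_u$ are exactly those of $T_{\le i}\setminus T''$. Whether $(v,\tau)\in\cA'_u$ depends only on $v$ and $\tau_1,\ldots,\tau_{s+1}$.
\item $\cX'_u$ is nonempty and $\rho_{s+1}$-spread.
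\item $|\cA'_u|^{|P_u|}/|\cX'_u|\le3\,|\cA_u|^{|P_u|}/|\cX_u|$.
\end{enumerate}
\end{definition}

The adversary is given in Figure \ref{fig_adv}. Lemma \ref{lem_valid} will show that all of its steps can be carried out.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
\begin{center}\textbf{The adversary for a protocol $\pi$}\end{center}
Start at the root, with the single block $(U,V)$ of depth $0$. For every bidder $u$, let $P_u=[d]$, $\cA_u=\Sigma$ and $\cX_u=\Sigma^{[d]}$.

\smallskip
While $\nu$ is not a leaf, let $u$ be its owner, let $(B_i,T_i)$ be her block, and let $m$ and $s$ be the size and depth of this block. Perform the following three steps.
\begin{enumerate}
\item \textbf{Answer.} The children of $\nu$ partition $\cX_u$ according to the message that $u$ sends. Choose a child $\nu'$ whose part contains at least an $L(\nu')/L(\nu)$ fraction of $\cX_u$. Replace $\cX_u$ by this part and move to $\nu'$.
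\item \textbf{Expose.} Apply Lemma \ref{lem_restore} to $\cX_u$ with $\rho=\rho_s$, obtaining $I$, $z$ and $\cX'$. Fix the positions $I$ to $z$, remove them from $P_u$, and replace $\cX_u$ by $\cX'$.
\item \textbf{Split.} If the block is open and now has at least $m/10$ live entries, choose a cut of it. Let $B''\subseteq B_i$ be a set of $|T''|$ bidders that contains the owners of all these live entries. Put $B':=B_i\setminus B''$ and $T':=T_i\setminus T''$.

Replace the block by $(B',T')$ followed by $(B'',T'')$, both of depth $s+1$. For every $w\in B'$, replace $(\cA_w,\cX_w)$ by $(\cA'_w,\cX'_w)$. The bidders of $B''$ keep their alphabets and families.
\end{enumerate}
\end{minipage}}
\caption{An adversary for protocols with any number of rounds.}
\label{fig_adv}
\end{figure}

\begin{remark}\label{rem_properties}
The following observations will be used repeatedly.
\begin{enumerate}[(i)]
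\item The child required in Step 1 exists, since the ratios $L(\nu')/L(\nu)$ sum to $1$. Its part is nonempty.
\item In a valid state every block has size at least $\gamma n/3\ge n^{0.98}$. By (V2), $|\cA_u|\ge n^{0.98}$ for every bidder $u$.
\item In a valid state, an open block of depth $s$ satisfies $(2/3)^s\ge\gamma$, and so $s+1\le h$.
\end{enumerate}
\end{remark}

\section{The lower bound}\label{sec_lb}

This section is devoted to the following theorem.

\begin{theorem}[Main Result]\label{thm_main}
Every deterministic protocol that decides whether $G$ has a perfect matching has cost $\Omega(n\log^2n)$. For every $1/n\le\eps\le1/12$, every deterministic protocol that $(1-\eps)$-estimates the optimum has cost $\Omega(n\log n\log(1/\eps))$. The implied constants are absolute.
\end{theorem}

The plan is to track the total deficiency, which starts at zero and is never negative. The answers raise it by at most the cost of the protocol. Each exposed entry lowers it by $\Omega(\log n)$. A split of a block of size $m$ raises it by only $O(m)$, and happens only after $m/10$ entries have been exposed in that block. Thus a cheap protocol causes few splits, and some block is still open when it stops. One further cut of that block yields a completion with no large matching. On the other hand, a bidder with small deficiency has ruled out few items, and this yields a completion with an almost perfect matching.

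We first have to show that cuts exist. The key fact is that a random halving of the alphabet leaves about the expected fraction of a spread family, and that what it leaves is still spread. The second conclusion is important. Without it, spreadness might have to be restored for a whole block of bidders at once, which could expose more live entries than the next split can absorb.

\begin{lemma}[Random halving]\label{lem_halving}
Let $|P|\le d$ and $\rho\le n^{-0.9}$, and let $\cX\subseteq\Sigma^P$ be $\rho$-spread. Fix any function $b:\Sigma\to\{\pm1\}$. For $\sigma\in_R\{\pm1\}^V$, define
\[ \cH_\sigma:=\{(v,\tau)\in\Sigma\;:\;b(v,\tau)=\sigma(v)\},\qquad \cX_\sigma:=\cX\cap\cH_\sigma^P. \]
Then with probability at least $1-n^{-2}$, the family $\cX_\sigma$ is $6\rho$-spread and
\[ \frac12\;\le\;\frac{2^{|P|}\,|\cX_\sigma|}{|\cX|}\;\le\;\frac32. \]
\end{lemma}

\begin{proof}
Let $\chi(v,\tau):=b(v,\tau)\sigma(v)$, so that $1+\chi$ is twice the indicator of $\cH_\sigma$. Let $x\in_R\cX$. For $I\subseteq P$ and $z\in\Sigma^I$, consider the following function of $\sigma$:
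\[ Y_{I,z}:=2^{|P\setminus I|}\cdot\Pr_x\big[x_I=z\ \text{ and }\ x_t\in\cH_\sigma\text{ for all }t\in P\setminus I\big]. \]
Expanding $\prod_{t\in P\setminus I}(1+\chi(x_t))$ gives
\[ Y_{I,z}=\Pr_x[x_I=z]+\sum_{\emptyset\ne J\subseteq P\setminus I}Z_J,
\qquad\text{where}\qquad
Z_J:=\sum_{w\in\Sigma^J}\Pr_x[x_I=z,\ x_J=w]\prod_{t\in J}\chi(w_t). \]

We bound the moment of $Z_J$ of order $q:=20d$. The expansion of $Z_J^q$ has one term for each sequence of $q|J|$ symbols. Since $\cX$ is $\rho$-spread, each term has absolute value at most $\rho^{q(|I|+|J|)}$. Its expectation over $\sigma$ is zero unless every item is named an even number of times in the sequence. In that case the $q|J|$ places of the sequence can be paired so that paired places name the same item. There are at most $(qd)^{q|J|/2}$ pairings, and $n\cdot4^h$ ways to choose the item and the two tags of each pair. Hence
\[ \E_\sigma\big[Z_J^q\big]\le\rho^{q(|I|+|J|)}\,\big(qd\cdot n\cdot4^h\big)^{q|J|/2}. \]
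As $q$ is even, this says that $\|Z_J\|_q\le\rho^{|I|}\lambda^{|J|}$, where $\lambda:=\rho\,2^h\sqrt{qdn}$. By \eqref{eq_params},
\[ d\lambda\le\sqrt{20}\,d^2\,n^{-0.9+0.02+0.5}=O(n^{-0.18}). \]
The triangle inequality therefore gives
\[ \Big\|Y_{I,z}-\Pr_x[x_I=z]\Big\|_q\le\rho^{|I|}\big((1+\lambda)^d-1\big)\le\tfrac12\,\rho^{|I|}\,n^{-0.1}. \]
By Markov's inequality applied to the $q$'th power, the bound
\begin{equation}\label{eq_conc}
\Big|Y_{I,z}-\Pr_x[x_I=z]\Big|\le\tfrac12\,\rho^{|I|}
\end{equation}
fails with probability at most $n^{-0.1q}=n^{-2d}$. There are at most $(|\Sigma|+1)^d\le n^{1.1d}$ pairs $(I,z)$. So with probability at least $1-n^{-0.9d}\ge1-n^{-2}$, the bound \eqref{eq_conc} holds for all of them.

Suppose it does. For $I=\emptyset$, it says that $Y_\emptyset=2^{|P|}|\cX_\sigma|/|\cX|$ lies in $[1/2,3/2]$. For $I\ne\emptyset$, it gives $Y_{I,z}\le\frac32\rho^{|I|}$, and so
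\[ \Pr_{x\in_R\cX_\sigma}[x_I=z]\le\frac{2^{|I|}\,Y_{I,z}}{Y_\emptyset}\le3\,(2\rho)^{|I|}\le(6\rho)^{|I|}. \qedhere \]
\end{proof}

The freedom to choose $b$ is what allows the adversary to protect any set of items from removal.

\begin{lemma}[Cuts exist]\label{lem_cut}
In a valid state, every open block of size $m$ with at most $m/5$ live entries has a cut.
\end{lemma}

\begin{proof}
Let the block be $(B_i,T_i)$, let $s$ be its depth, and let $F\subseteq T_i$ be the set of items named by its live entries. Recall that $s+1\le h$. Define
\[ b(v,\tau):=\begin{cases}+1&\text{if }v\in T_i\setminus F,\\ \tau_{s+1}&\text{otherwise.}\end{cases} \]
Choose $\sigma\in_R\{\pm1\}^V$, and for $u\in B_i$ put
\[ T'':=\{v\in T_i\setminus F:\sigma(v)=-1\},\qquad\cA'_u:=\cA_u\cap\cH_\sigma,\qquad\cX'_u:=\cX_u\cap\cH_\sigma^{P_u}. \]

Property (C2) holds for every $\sigma$. Indeed, an item of $T_i\setminus F$ loses all its symbols if it lies in $T''$, and keeps all of them otherwise. Any other item $v\in T_{\le i}$ keeps those of its symbols that have $\tau_{s+1}=\sigma(v)$. There is at least one such symbol in $\cA_u$, because by (V2) membership in $\cA_u$ does not depend on $\tau_{s+1}$. Moreover, membership in $\cH_\sigma$ depends only on $v$ and $\tau_{s+1}$.

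For (C1), the set $T''$ is disjoint from $F$. Its size is binomial, with mean between $2m/5$ and $m/2$ and variance at most $m/4$. By Chebyshev's inequality, it lies in $[m/3,2m/3]$ with probability $1-O(1/m)$.

For (C3) and (C4), fix $u\in B_i$. The family $\cX_u$ is $\rho_s$-spread by (V4). The full cube $\cA_u^{P_u}$ is also $\rho_s$-spread, since $|\cA_u|\ge n^{0.98}\ge1/\rho_s$. Apply Lemma \ref{lem_halving} to both. With probability at least $1-2n^{-2}$, the family $\cX'_u$ is $\rho_{s+1}$-spread and
\[ |\cX'_u|\ge\tfrac12\cdot2^{-|P_u|}\,|\cX_u|,\qquad|\cA'_u|^{|P_u|}\le\tfrac32\cdot2^{-|P_u|}\,|\cA_u|^{|P_u|}. \]
These give (C3) and (C4) for $u$. The total probability of failure is at most $O(1/m)+2m/n^2<1$, so some $\sigma$ defines a cut.
\end{proof}

\begin{lemma}\label{lem_valid}
The adversary can carry out all of its steps. Initially and after each iteration, the state is valid and every open block of size $m$ has fewer than $m/10$ live entries. Moreover, the entries that are live in a block when it is split are never live again.
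\end{lemma}

\begin{proof}
The initial state has the required properties. Consider an iteration, in the notation of Figure \ref{fig_adv}. After Step 1, every completion reaches the new node. Steps 2 and 3 only shrink the set of completions, so they preserve this. Step 2 restores (V4). It preserves (V3), because the symbols it exposes belong to $\cA_u$. Hence the state is valid after Step 2.

Only the block of $u$ has gained live entries, and it has gained at most $d$. So if Step 3 applies, the block has at most $m/10+d\le m/5$ live entries, and Lemma \ref{lem_cut} provides a cut. The live entries have at most $m/5\le|T''|$ owners, so $B''$ can be chosen.

Both new blocks have size between $m/3$ and $2m/3$, and $m\ge\gamma n$, which gives (V1). For a bidder of $B'$, properties (V2) and (V4) are (C2) and (C3). She had no live entries, so her exposed entries name items of the old set $T_{<i}$, which gives (V3). For a bidder of $B''$, the union of the item sets up to and including her own block has not changed, and $\rho_s\le\rho_{s+1}$. So (V2)--(V4) continue to hold for her. Bidders of other blocks are unaffected.

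By (C1), each entry that was live in the old block now belongs to a bidder of $B''$ and names an item of $T'$. Thus neither new block has a live entry. An exposed entry that is not live names an item in a block earlier than its owner's, and later splits preserve this.
\end{proof}

We can now show that a cheap protocol fails to separate graphs with an almost perfect matching from graphs that are far from having one. Theorem \ref{thm_main} will be an easy consequence.

\begin{theorem}\label{thm_gap}
Let $n^{-1/100}\le\gamma\le1/2$, and let $\pi$ be a deterministic protocol with
\[ \cost(\pi)\le10^{-3}\cdot n\log n\log(1/\gamma). \]
Then there are graphs $G^+$ and $G^-$ such that $\Pi(G^+)=\Pi(G^-)$ and
\[ |\cM(G^+)|\ge n-n^{0.95},\qquad|\cM(G^-)|\le n-\gamma n/3. \]
\end{theorem}

\begin{proof}
Write $C:=\cost(\pi)$, and run the adversary until it reaches a leaf. All completions of the final state have the same transcript, and we will find $G^+$ and $G^-$ among them. Let $R$ be the total number of exposed entries. Let $S$ be the sum of the sizes of all blocks that were split during the run.

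\begin{claim}[Accounting]\label{cl_account}
We have $S\le10R$, and in the final state
\[ \sum_{u\in U}D_u+0.02\,R\log n\le C. \]
\end{claim}

\begin{proof}
A block of size $m$ has at least $m/10$ live entries when it is split. By Lemma \ref{lem_valid}, no entry is counted in this way twice. Hence $S\le10R$.

The sum $\sum_uD_u$ is initially $0$, and it changes as follows.
\begin{itemize}
\item Step 1 raises it by at most $\log(L(\nu)/L(\nu'))$. Along the path from the root to the leaf, these terms add up to $C$.
\item Step 2 removes $|I|$ free positions and leaves at least a $\rho_s^{|I|}$ fraction of $\cX_u$. It therefore lowers the sum by at least
\[ |I|\log(\rho_s|\cA_u|)\ge|I|\log\big(n^{-0.95}\cdot n^{0.98}\big)=0.03\,|I|\log n. \]
\item By (C4), splitting a block of size $m$ raises the sum by at most $m\log3\le2m$.
\end{itemize}
Thus at the end $\sum_uD_u\le C-0.03\,R\log n+2S$. Finally, $2S\le20R\le0.01\,R\log n$ for large $n$.
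\end{proof}

\begin{claim}[A completion with a small matching]\label{cl_no}
Some completion $G^-$ has $|\cM(G^-)|\le n-\gamma n/3$.
\end{claim}

\begin{proof}
We first show that some block is open. A split increases by one the depth of every bidder in the block, so $S$ is the sum over all bidders of the depth of their final block. If no block were open, then by (V1) every depth would exceed $\log_3(1/\gamma)$, and we would have $S>\frac12n\log(1/\gamma)$. But Claim \ref{cl_account} gives
\[ S\le10R\le\frac{500\,C}{\log n}\le\frac12\,n\log(1/\gamma). \]

So let $(B_i,T_i)$ be an open block. By Lemmas \ref{lem_valid} and \ref{lem_cut}, it has a cut. Fill the free positions of \emph{every} $u\in B_i$ with a member of $\cX'_u$, and those of every other bidder $w$ with any member of $\cX_w$. Call this completion $G^-$.

All neighbors of $B_{\le i}$ lie in $T_{\le i}\setminus T''$. For bidders of earlier blocks this follows from (V2) and (V3). For bidders of $B_i$, it follows from (C2) for the free positions, and from (V3) and (C1) for the exposed ones. Since $|B_{\le i}|=|T_{\le i}|$, every matching leaves at least $|T''|\ge\gamma n/3$ bidders unmatched.
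\end{proof}

\begin{claim}[A completion with a large matching]\label{cl_yes}
Some completion $G^+$ has $|\cM(G^+)|\ge n-n^{0.95}$.
\end{claim}

\begin{proof}
Call a pair $(u,v)\in B_i\times T_i$ \emph{excluded} if no member of $\cX_u$ contains a symbol naming $v$. Let $e_u$ be the number of excluded pairs that contain $u$, and let $R_u:=d-|P_u|$ be her number of exposed entries.

Suppose that $|P_u|\ge d/2$. By (V2), each excluded item is named by some symbol of $\cA_u$, and so $|\cX_u|\le(|\cA_u|-e_u)^{|P_u|}$. Hence
\[ D_u\ge-|P_u|\log\Big(1-\frac{e_u}{|\cA_u|}\Big)\ge\frac d2\cdot\frac{e_u}{|\Sigma|}. \]
If instead $|P_u|<d/2$, then $R_u>d/2$, and $e_u\le n\le2|\Sigma|R_u/d$. In both cases $e_u\le2|\Sigma|(D_u+R_u)/d$. Summing over $u$, and using Claim \ref{cl_account}, \eqref{eq_params} and $C\le n\log^2n$, we get
\[ \sum_ue_u\le\frac{2|\Sigma|}{d}\Big(\sum_uD_u+R\Big)\le2n^{0.92}\,C\le n^{1.93}. \]

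For a block $(B_i,T_i)$ of size $m$, the set $B_i\times T_i$ is a disjoint union of $m$ perfect matchings. One of them contains at most $\frac1m\sum_{u\in B_i}e_u$ excluded pairs. Every block has size at least $n^{0.98}$, so the union of these matchings over all blocks is a perfect matching between $U$ and $V$ with at most $n^{0.95}$ excluded pairs.

For each of its pairs $(u,v)$ that is not excluded, fill the free positions of $u$ with a member of $\cX_u$ that names $v$. Complete the remaining bidders arbitrarily. These choices concern different bidders, so they can all be made together.
\end{proof}

Claims \ref{cl_no} and \ref{cl_yes} complete the proof of Theorem \ref{thm_gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose that $\pi$ $(1-\eps)$-estimates the optimum, and let $\gamma:=\max\{6\eps,n^{-1/100}\}$. If $G^+$ and $G^-$ were as in Theorem \ref{thm_gap}, their common output would be at most $n-\gamma n/3$, and also at least
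\[ (1-\eps)(n-n^{0.95})\ge n-\gamma n/6-n^{0.95}>n-\gamma n/3. \]
This is impossible, so $\cost(\pi)>10^{-3}\,n\log n\log(1/\gamma)$. For $1/n\le\eps\le1/12$ we have $\log(1/\gamma)\ge\frac1{100}\log(1/\eps)$, which proves the second statement.

Now suppose that $\pi$ decides the existence of a perfect matching in markets with $N$ bidders and $N$ items. Let $p:=\lceil N^{0.95}\rceil$ and $n:=N-p$. Given a graph $G$ with $n$ vertices on each side, add $p$ bidders who want every item and $p$ items that every bidder wants. The new graph has a perfect matching if and only if $|\cM(G)|\ge n-p$. The inputs of the new bidders are fixed, so $\pi$ yields an $n$-bidder protocol for this threshold question with no more leaves than $\pi$. Since $n^{0.95}\le p<n^{0.99}/3$, Theorem \ref{thm_gap} with $\gamma=n^{-1/100}$ shows that
\[ \cost(\pi)>10^{-5}\,n\log^2n=\Omega(N\log^2N). \qedhere \]
\end{proof}

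\begin{corollary}\label{cor_demand}
A deterministic algorithm needs $\Omega(n\log n)$ demand queries to decide whether a perfect matching exists. For $1/n\le\eps\le1/12$, it needs $\Omega(n\log(1/\eps))$ demand queries to $(1-\eps)$-estimate the optimum.
\end{corollary}

\begin{proof}
A demand query is answered by one bidder and has at most $n+1$ possible answers. So an algorithm that makes at most $Q$ queries is a protocol of cost at most $Q\log(n+1)$.
\end{proof}

\section{A matching upper bound}\label{sec_ub}

It remains to show that Theorem \ref{thm_main} is tight. For the exact problem this follows from the cutting-plane algorithm of \cite{BBEMN22}. We give a short variant that has the right dependence on $\eps$, using an annealing schedule in the spirit of \cite{KV06}. It applies to general unit-demand bidders. Bidder $u$ has a value $w(u,v)\in\{0,1,\ldots,W\}$ for each item $v$, and $\OPT$ denotes the maximum total value of a matching.

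\begin{theorem}\label{thm_ub}
Let $W\le n^{O(1)}$ and $0<\eps\le1/2$. There is a deterministic protocol with volunteers that finds a matching of value at least $(1-\eps)\OPT$ and writes $O(n\log n\log(1/\eps))$ bits. In particular, taking $\eps=1/(2nW)$, it finds an optimal matching with $O(n\log^2n)$ bits.
\end{theorem}

We use the following form of Gr\"unbaum's inequality.

\begin{fact}[\cite{LV07}]\label{fact_grunbaum}
Under a probability distribution on $\R^N$ with a log-concave density, every closed halfspace that contains the mean has probability at least $1/e$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm_ub}]
A bidder \emph{announces} a pair $(u,v)$ by writing $u$, $v$ and $w(u,v)$, which takes $O(\log n)$ bits. Let $H$ be the set of announced pairs, and let $\OPT(H)$ be the maximum value of a matching contained in $H$. Put $N:=2n$, and for $\beta>0$ define
\[ \cK(H):=\big\{y\in\R_{\ge0}^{U\cup V}:y_u+y_v\ge w(u,v)\text{ for all }(u,v)\in H\big\},\qquad
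Z_\beta(H):=\beta^N\int_{\cK(H)}e^{-\beta\|y\|_1}\,dy. \]
Let $\bar y=\bar y(H,\beta)$ be the mean of the log-concave distribution on $\cK(H)$ with density proportional to $e^{-\beta\|y\|_1}$.

By linear programming duality, the minimum of $\|y\|_1$ over $\cK(H)$ is $\OPT(H)$. Let $y^*$ attain it. Since $y^*+\R_{\ge0}^N\subseteq\cK(H)\subseteq\R_{\ge0}^N$, and $\|y\|_1\ge\OPT(H)$ on $\cK(H)$, we have
\begin{equation}\label{eq_Z}
e^{-\beta\,\OPT(H)}\le Z_\beta(H)\le1,\qquad Z_{2\beta}(H)\le2^Ne^{-\beta\,\OPT(H)}Z_\beta(H).
\end{equation}
Moreover, $e^{\beta\,\OPT(H)}Z_\beta(H)$ is the integral of $e^{-\sum_jz_j}$ over the set $\beta(\cK(H)-y^*)$. This set grows with $\beta$, because $\cK(H)-y^*$ is convex and contains the origin. So the logarithmic derivative of this integral with respect to $\beta$ is nonnegative, which means that
\begin{equation}\label{eq_mean}
\|\bar y\|_1\le\OPT(H)+N/\beta.
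\end{equation}

\paragraph{The protocol.}
For $j=\lfloor\log W\rfloor,\ldots,0$, as long as some unmatched bidder values an unmatched item at $2^j$ or more, the first such bidder announces such a pair and is matched. This is the greedy algorithm for the values rounded down to powers of two. It makes at most $n$ announcements, and finds a matching of value $g$ with $\OPT/4\le g\le\OPT$. If $g=0$, stop. Otherwise set $\beta:=N/g$ and repeat the following.
\begin{itemize}
\item If some bidder $u$ has an item $v$ with $\bar y_u+\bar y_v<w(u,v)$, the first such bidder announces such a pair.
\item If nobody volunteers and $\beta\ge N/(\eps g)$, output an optimal matching of $H$.
\item If nobody volunteers and $\beta<N/(\eps g)$, double $\beta$.
\end{itemize}

\paragraph{Analysis.}
When nobody volunteers, $\bar y$ satisfies the constraints of all pairs. Weak duality and \eqref{eq_mean} then give
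\begin{equation}\label{eq_gap}
\OPT\le\OPT(H)+N/\beta.
\end{equation}
Hence the output has value at least $\OPT-\eps g\ge(1-\eps)\OPT$.

To count the announcements, consider the potential $\Phi:=\ln Z_\beta(H)+\beta\,\OPT$. By \eqref{eq_Z}, it is always nonnegative, and just after the greedy phase it is at most $4N$. An announcement removes from $\cK(H)$ a halfspace that contains $\bar y$, so by Fact \ref{fact_grunbaum} it lowers $\Phi$ by at least $\ln\frac e{e-1}$. By \eqref{eq_Z} and \eqref{eq_gap}, doubling $\beta$ raises $\Phi$ by at most
\[ N\ln2+\beta\,(\OPT-\OPT(H))\le2N. \]
There are at most $\lceil\log(1/\eps)\rceil$ doublings, and therefore $O(n\log(1/\eps))$ announcements. Besides these, the board contains only $O(\log W+\log(1/\eps))$ blanks.
\end{proof}

\end{document}
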